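\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem*{lvw}{Theorem LVW}
\newtheorem*{bd}{Conjecture BD}
\newtheorem*{ev}{Theorem E}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\dimH}{\dim_{\rm H}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ini}{in}

\begin{document}
\title{The codimension formula for well approximable points in arbitrary missing digit sets}
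\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{135mm}
{\footnotesize {\bf Abstract.} Let $C(b,D)$ be a missing digit set in base $b$, and let $W_t(\psi)$ be the set of numbers that are $\psi$-well approximable by fractions $p/t^n$. We prove that
$\dimH(W_t(\psi)\cap C(b,D))=\dimH W_t(\psi)+\dimH C(b,D)-1$
whenever $b$ and $t$ are multiplicatively independent and $\dimH W_t(\psi)$ is close enough to one. Nothing is assumed about the digit set or the prime divisors of $b$ and $t$, and the fractions may be shifted arbitrarily. For the middle-third Cantor set this proves, for small exponents, the formula conjectured by Bugeaud and Durand in every base that is not a power of three. The main step is to show that the image of the Cantor measure under multiplication by $t^n$ gives every arc of length at least $t^{-\tau_0n}$ its expected mass, up to a subexponential factor.}
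\end{minipage}
\end{center}

\begin{center}{\footnotesize {\bf Key words:} Diophantine approximation, missing digit sets, Hausdorff dimension, subset sums}\end{center}

\section{Introduction}
\subsection{Background and motivation}

Mahler \cite{Mah} asked how well the irrational points of the middle-third Cantor set $C$ can be approximated by rationals, and he distinguished between rationals inside and outside $C$. This paper is about the second kind of approximation, with denominators restricted to the powers of one integer.

Fix an integer $b\ge3$ and a set $D\subseteq\{0,\dots,b-1\}$ with $\#D\ge2$. The \emph{missing digit set} $C(b,D)$ consists of the numbers $x=\sum_{j\ge1}x_jb^{-j}$ with all $x_j\in D$. Choosing the digits independently and uniformly defines a probability measure $\mu$ on it. For an integer $t\ge2$, a function $\psi:\mathbb N\to(0,\infty)$ and a real sequence $\mathbf y=(y_n)$, put
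\[
W_t(\psi,\mathbf y):=\Big\{x\in[0,1]:\Big|x-\frac{p+y_n}{t^n}\Big|<\psi(n)\ \text{ for infinitely many }(p,n)\in\Z\times\mathbb N\Big\}.
\]
We write $W_t(\psi)$ when $\mathbf y=0$. Let
\[
\gamma:=\frac{\log\#D}{\log b},\qquad \lambda_\psi:=\liminf_{n\to\infty}\frac{-\log\psi(n)}{n\log t}.
\]
Then $\dimH C(b,D)=\gamma$, and $\dimH W_t(\psi,\mathbf y)=1/\lambda_\psi$ if $\lambda_\psi\ge1$.

Levesley, Salp and Velani \cite{LSV} showed that the dimension of $W_3(\psi)\cap C$ is the product of the two dimensions. Li, Li and Wu \cite{LLW} extended this to multiplicatively dependent $b$ and $t$, when $D$ contains $0$ or $b-1$. They conjectured the same for independent $b$ and $t$ with the same prime divisors. Li, Velani and Wang \cite{LVW} disproved that conjecture, using special digit sets and rapidly decreasing $\psi$. They also showed that the product is always an upper bound.

\begin{lvw}
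For all $b$, $D$, $t$ and $\psi$,
\[
\dimH(W_t(\psi)\cap C(b,D))\le\dimH W_t(\psi)\cdot\dimH C(b,D).
\]
\end{lvw}

For independent bases it is natural to expect that the codimensions add instead. Let $v_t(x)$ be the supremum of those $v$ for which $\|t^nx\|<t^{-vn}$ infinitely often, where $\|\cdot\|$ is the distance to the nearest integer. The following is the second part of Conjecture~2 of Bugeaud and Durand \cite{BD}.

\begin{bd}
Let $\gamma=\log2/\log3$ and suppose that $t$ is not a power of three. Then, for $0\le v\le\gamma/(1-\gamma)$,
\[
\dimH\{x\in C:v_t(x)\ge v\}=\frac1{1+v}+\gamma-1 .
\]
\end{bd}

Work on coprime bases has concentrated on the $\mu$-measure of $W_t(\psi)$. Following partial results in \cite{ACY,ABCY,Bak}, Chow and Yu \cite{CY} proved Velani's conjecture: if $b$ is a prime not dividing $t$ and $t^n\psi(n)$ is non-increasing, then $\mu(W_t(\psi))$ is $0$ or $1$ according as $\sum t^n\psi(n)$ converges or diverges. This concerns targets $t^n\psi(n)$ of polynomial size in $n$, whereas the dimension problem concerns exponentially small targets. He and Liao \cite{HL} proved the analogue of Conjecture~BD for unrestricted denominators and exponents near the Dirichlet exponent. In that problem one can average over the denominators of a given size. Here there is only one.

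\subsection{Main results}

From now on $b$ and $t$ are multiplicatively independent. Put
\[
\alpha=\alpha(b,t):=\frac{\log b}{\log t}\,\min_{p\mid b}\frac{\ord_p t}{\ord_p b},
\]
where $p$ runs over primes. Independence gives $0\le\alpha<1$. Moreover $\alpha=0$ if some prime divisor of $b$ does not divide $t$. Our results hold with
\[
\tau_0=\tau_0(b,t):=c(b)\,(1-\alpha),
\]
where $0<c(b)\le\log2/(2\log b)$ is a constant depending only on $b$.

\begin{theorem}\label{main}
Suppose that $1\le\lambda_\psi<1+\tau_0$. Then, for every digit set $D$ with $\#D\ge2$ and every sequence $\mathbf y$,
\begin{equation}\label{formula}
\dimH\big(W_t(\psi,\mathbf y)\cap C(b,D)\big)=\dimH W_t(\psi,\mathbf y)+\dimH C(b,D)-1=\frac1{\lambda_\psi}+\gamma-1 .
\end{equation}
\end{theorem}

In particular, Conjecture~BD holds for every $t$ that is not a power of three and all $v<\tau_0(3,t)$. One can also prescribe the exponent exactly, in many bases at once.

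\begin{corollary}\label{cor}
Let $v>0$, and let $\mathcal T$ be a non-empty set of integers $t\ge2$, each multiplicatively independent of $b$ and with $\tau_0(b,t)>v$. Then
\[
\dimH\{x\in C(b,D):v_t(x)=v\text{ for all }t\in\mathcal T\}=\frac1{1+v}+\gamma-1 .
\]
If $v<c(b)$, then $\mathcal T$ may consist of all integers $t\ge2$ coprime to $b$.
\end{corollary}

Both statements come from an estimate that holds for every large $n$. Throughout, $\nu:=n\log t/\log b$, so that $t^n=b^\nu$.

\begin{theorem}\label{local}
As $n\to\infty$, uniformly over all arcs $U\subseteq\R/\Z$ of length $|U|\ge t^{-\tau_0n}$,
\[
\mu\{x:t^nx\in U\}=|U|\,e^{o(n)} .
\]
The same holds, uniformly, after conditioning $\mu$ on the first $\lfloor(1-\gamma/2)\nu\rfloor$ digits of $x$.
\end{theorem}

\begin{remark}
We do not prove Conjecture~BD in its full range. The constant $c(b)$ is computable but very small. The term $o(n)$ is ineffective, because it depends on the Subspace Theorem.
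\end{remark}

\subsubsection{An example: the restriction on $\lambda_\psi$}

In the generality of Theorem~\ref{main}, some restriction on $\lambda_\psi$ is necessary beyond the positivity of \eqref{formula}. The following is a case of \cite[Theorem 1.1(i)]{LVW}. Take $b=6$, $t=12$, $D=\{1,2,3,4\}$ and $\psi(n)=6^{-2n-1}$. Each $p/12^n$ is a multiple of $6^{-2n}$, so a number within $\psi(n)$ of it has the digit $0$ or $5$ in position $2n+1$. Hence $W_{12}(\psi)\cap C(6,D)$ is empty, although the right side of \eqref{formula} is $0.467\ldots$. Theorem~\ref{main} says that all such arithmetic effects disappear when $\lambda_\psi$ is near one.

\subsubsection{The method}

Estimates for individual Fourier coefficients $\widehat\mu(ht^n)$ seem far too weak to give Theorem~\ref{local}. We use three other ingredients.

\begin{itemize}
\item The sum of $|\widehat\mu(ht^n)|$ over an exponentially long range of $h$ is $e^{o(n)}$ (Proposition~\ref{sum}). A correlation inequality of Ginibre \cite{Gin} reduces this to a statement about boundedly many long blocks of digits, where the Subspace Theorem applies. The comparison is in the spirit of Samorodnitsky's inequality between noise and erasures \cite{Sam}. This gives the upper bound.
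\item Any target can be reached by changing a sparse set of digits (Proposition~\ref{cover}). The usual Fourier argument for such covering statements loses a logarithm, as it does for additive bases in \cite{ALM}. We avoid the loss by constructing a holomorphic function on a complex torus. The idea of minimising a log discrepancy plus the logarithm of an exponential average of vanishing orders, and of showing by a first variation that the minimiser is centred at a point, comes from the proof of Fujita's freeness conjecture \cite{OAI}. No result of that paper is used.
\item A maximum principle for a polynomial in one complex variable combines these two facts into the lower bound (\S\ref{last}).
\end{itemize}

\section{Preliminaries: $S$-units, valuations and dimension}\label{prelim}

Put
\[
M:=\frac{(1-\alpha)\log2}{2\log b}\,\nu,\qquad \cN:=\Z\cap(\nu-M,\nu],\qquad \theta_j:=t^nb^{-j}.
\]
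Then $M\le\gamma\nu/2$, and $j-\alpha\nu\ge M$ for $j\in\cN$. By considering a prime that attains the minimum in the definition of $\alpha$, we see that
\begin{equation}\label{den}
\text{for $j\in\cN$, the reduced denominator of $\theta_j$ is at least $2^M$.}
\end{equation}

Our only Diophantine input is the following consequence of the Subspace Theorem, due to Evertse \cite[Corollary 1]{Ev}. Let $[X]$ be the largest positive divisor of $X$ that is coprime to $bt$.

\begin{ev}
Let $m\ge1$ and $\eta>0$. If $X_0,\dots,X_m$ are integers with greatest common divisor $1$ and sum $0$, and no non-empty proper subsum vanishes, then
$\prod_i[X_i]\gg\max_i|X_i|^{1-\eta}$. The implied constant depends only on $b,t,m,\eta$.
\end{ev}

\begin{lemma}\label{blocks}
Fix $r\ge1$ and $\varepsilon>0$, and let $n$ be large. Let $u>0$, and let $j_1<\dots<j_r$ be elements of $\cN$ with $j_{a+1}-j_a\ge u$. If $h$ is an integer with $1\le h<2^M$ and $h\le b^{ru-\varepsilon n}$, then
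\[
\max_a\|h\theta_{j_a}\|\ge b^{-u}.
\]
\end{lemma}

\begin{proof}
Suppose not. Let $X=ht^n$, let $p_a$ be the integer nearest to $h\theta_{j_a}$, and put $j_0=0$, $p_0=X$. Define $c_a=p_a-b^{j_{a+1}-j_a}p_{a+1}$ for $0\le a<r$, and $c_r=p_r$. Then
\[
X=\sum_{a=0}^rc_ab^{j_a},\qquad |c_a|\le2b^{j_{a+1}-j_a-u}\quad(a<r),\qquad 1\le c_r\le2Xb^{-j_r}.
\]
By \eqref{den}, $c_0\ne0$. Since $u\ge\varepsilon n/r$ is large, each non-zero term $c_ab^{j_a}$ exceeds in modulus the sum of the moduli of the earlier terms. So, once the zero terms are deleted, the equation has no vanishing proper subsum. Divide it by the greatest common divisor $G$ of its terms. We have $[X/G]\le h$, $[c_0/G]\le|c_0|/G$ and $[c_ab^{j_a}/G]\le|c_a|$. Theorem~E gives
\[
h\,b^{-ru}X/G\gg(X/G)^{1-\eta}\ge X^{1-\eta}/G .
\]
Thus $b^{\varepsilon n}\le b^{ru}/h\ll X^\eta\le(2^Mt^n)^\eta$, which is false for small $\eta$ and large $n$.
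\end{proof}

Next we recall some facts about valuations, which are needed only in \S\ref{seccover}. Let $\G=(\C^*)^d$. Its regular functions are the Laurent polynomials in $z_1,\dots,z_d$. By a \emph{valuation} we mean a quasi-monomial valuation centred on $\G$. It is given by a proper birational morphism $\phi:Y\to\G$ with $Y$ smooth, local coordinates at a point of $Y$, and weights $w_1,\dots,w_d\ge0$ for these coordinates. The value $v(f)$ is the least weight of a monomial in the Taylor series of $\phi^*f$. The \emph{centre} of $v$ is the closure of the image of the locus where the coordinates of positive weight vanish. The \emph{log discrepancy} is $A(v)=\sum w_i+v(\mathrm{Jac}\,\phi)$. Both depend only on $v$.

For non-zero ideals $\mathfrak a_i$ and real numbers $c_i\ge0$, call $\prod\mathfrak a_i^{c_i}$ \emph{singular} at $\zeta\in\G$ if $\prod|\mathfrak a_i|^{-2c_i}$ is not integrable near $\zeta$. Here $|\mathfrak a|^2$ is the sum of the squared moduli of a set of generators.

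\begin{itemize}
\item[(V1)] \emph{Retraction} \cite[\S\S4--5]{JM}. Fix a log resolution of finitely many non-zero functions $f$. For every $v$ there is a valuation $v'$, monomial in the components of the normal crossing divisor, with $v'(f)=v(f)$ for all these $f$ and $A(v')\le A(v)$.
\item[(V2)] \emph{Valuative criterion} (\cite[\S9.3.D]{Laz} and (V1)). The product $\prod\mathfrak a_i^{c_i}$ is singular at $\zeta$ if and only if $A(v)\le\sum c_iv(\mathfrak a_i)$ for some non-trivial $v$ whose centre contains $\zeta$.
\item[(V3)] \emph{Summation formula} \cite{Tak,JoM}. If $\prod\mathfrak a_i^{c_i}$ is singular at $\zeta$ whenever $\sum c_i=c$, then so is $(\sum\mathfrak a_i)^c$.
\item[(V4)] \emph{H\"ormander's estimate} \cite[Chapter 5]{Dem}. Let $\varphi$ be plurisubharmonic on $\G$, with $i\partial\bar\partial\varphi$ bounded below by a K\"ahler form. Let $\chi$ be smooth and compactly supported, with $e^{-\varphi}$ integrable on the support of $\bar\partial\chi$. Then $\bar\partial\chi_1=\bar\partial\chi$ for some function $\chi_1$ such that $|\chi_1|^2e^{-\varphi}$ is integrable for Haar measure on $\G$.
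\end{itemize}

We end the section by deducing the dimension statements. A \emph{cylinder of level $j$} is a set of digit sequences whose first $j$ digits are prescribed, and $\mathcal F_j$ is the $\sigma$-algebra generated by these cylinders.

\begin{proof}[\rm\textbf{Proof of Theorem~\ref{main} and Corollary~\ref{cor} modulo Theorem~\ref{local}}]
Let $\tau=\lambda_\psi-1$ and $s=\gamma-\tau/(1+\tau)$. We may assume that $\tau>0$. The case $\tau=0$ follows on replacing $\psi(n)$ by $\min(\psi(n),t^{-(1+\tau')n})$ and letting $\tau'\to0$.

For $0<\tau'\le\tau_0$, put $\delta=t^{-\tau'n}$ and $T=\lceil(1+\tau')\nu\rceil$. Let $E(n,\tau')$ be the union of the cylinders of level $T$ that contain a point with $\|t^nx-y_n\|<\delta$. All points of $E(n,\tau')$ satisfy $\|t^nx-y_n\|<2\delta$. Hence Theorem~\ref{local} gives
\begin{equation}\label{E1}
\mu(E(n,\tau')\mid\mathcal F_a)=\delta e^{o(n)},\qquad a:=\lfloor(1-\gamma/2)\nu\rfloor .
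\end{equation}
A cylinder whose level lies between $\nu$ and $T$ contains $O(1)$ of the cylinders making up $E(n,\tau')$. Hence
\begin{equation}\label{E2}
\mu(E(n,\tau')\mid\mathcal F_j)\ll b^{-\gamma(T-\max(j,\nu))}\qquad(j\le T).
\end{equation}

\emph{Upper bound.} If $\tau'<\tau$, every point of $W_t(\psi,\mathbf y)\cap C(b,D)$ lies in infinitely many $E(n,\tau')$. By \eqref{E1}, the latter set is covered by $b^{\gamma T-\tau'\nu+o(n)}$ intervals of length $b^{-T}$. So the dimension is at most $\gamma-\tau'/(1+\tau')$. Let $\tau'\to\tau$.

\emph{Lower bound.} Choose a rapidly increasing sequence $n_k$, and numbers $\tau_k\to\tau$ in $(0,\tau_0]$, with $2t^{-(1+\tau_k)n_k}\le\psi(n_k)$. Let $E_k=E(n_k,\tau_k)$ and define $\nu_k,a_k,T_k$ accordingly. We arrange that $T_1+\dots+T_k<a_{k+1}/k$. Let $\mu'$ be the probability measure whose density with respect to $\mu$ on $\mathcal F_{a_{k+1}}$ is
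\[
\prod_{l\le k}\frac{\mathbf 1_{E_l}}{\mu(E_l\mid\mathcal F_{a_l})}.
\]
It is carried by $W_t(\psi,\mathbf y)\cap C(b,D)$. Let $a_k<j\le a_{k+1}$. By \eqref{E1} and \eqref{E2}, the density of $\mu'$ on $\mathcal F_j$ is at most $b^{e_j+o(j)}$, where
\[
e_j=\tau_k\nu_k-\gamma\big(T_k-\max(j,\nu_k)\big)_+ .
\]
We claim that $e_j\le j\tau_k/(1+\tau_k)$. For $j\ge\nu_k$ this follows from $\gamma\ge\tau_k/(1+\tau_k)$. For $j<\nu_k$ it follows from $e_j\le(1-\gamma)\tau_k\nu_k$ and
\[
j\ge(1-\gamma/2)\nu_k\ge(1-\gamma)(1+\tau_k)\nu_k ,
\]
since $\tau_k\le\gamma/2$. Thus cylinders of level $j$ have $\mu'$-measure at most $b^{-(s-o(1))j}$. By the mass distribution principle, $\mu'$ vanishes on all sets of dimension less than $s$. This proves Theorem~\ref{main}.

For the corollary, make the same construction with $\mathbf y=0$ and $\tau_k=v$. Let the base depend on $k$ and take each value in $\mathcal T$ infinitely often, and choose $n_k$ so large that the error terms are $o(\nu_k)$. Then $\mu'$-almost every $x$ has $v_t(x)\ge v$ for all $t\in\mathcal T$. By the upper bound, each of the countably many sets $\{x\in C(b,D):v_t(x)\ge v+1/l\}$ has dimension less than $s$, and so is $\mu'$-null. The same upper bound shows that the dimension is at most $s$.
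\end{proof}

\section{Proof of Theorem~\ref{local}}

We use two propositions. The first says that few multiples of $t^n$ have a sparse expansion in base $b$.

\begin{proposition}\label{sum}
For every $s>0$ there is $c=c(b,s)>0$ such that
\[
\sum_{|h|\le b^{cM}}\exp\Big(-s\sum_{j\in\cN}\|h\theta_j\|^2\Big)=e^{o(n)}.
\]
\end{proposition}

The second does not involve $t$. Its point is that $J$ depends on neither $K$ nor $m$.

\begin{proposition}\label{cover}
Let $B\ge2$, $K\ge1$ and $J\ge28(B+1)\log(B+1)$ be integers. Let $\vartheta_{ij}$ $(1\le i\le J,\ 0\le j\le m)$ be rational numbers such that $\vartheta_{i,j+1}=b_{ij}\vartheta_{ij}$ for $j<m$, with integers $1\le b_{ij}\le B$. Suppose that
\begin{equation}\label{hyp}
\|h\vartheta_{i0}\|\ge(b_{i0}\cdots b_{i,m-1})^{-1}\qquad(1\le i\le J,\ 1\le h<K).
\end{equation}
Then for every $y\in\R$ there are $\epsilon_{ij}\in\{0,1\}$ with
$\big\|\sum_{i,j}\epsilon_{ij}\vartheta_{ij}-y\big\|<3/(2K)$.
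\end{proposition}

\subsection{Proof of Proposition~\ref{sum}}

Let $\omega(x)=1-\cos2\pi x$, so that $8\|x\|^2\le\omega(x)\le2\pi^2\|x\|^2$. Fix $H\ge1$. By a \emph{weight} we mean a function on $\Z$ of the form
\[
w(h)=\exp\Big(-h^2/H^2-\sum_i s_i\,\omega(h\beta_i)\Big),
\]
with finitely many $s_i\ge0$ and $\beta_i\in\R$. Put $\Theta(w)=\sum_hw(h)$, so that $1\le\Theta(w)\le3H$. Let $\langle\cdot\rangle_w$ be the average with respect to $w/\Theta(w)$. The next lemma is a case of Ginibre's inequality, and we include his proof.

\begin{lemma}\label{ginibre}
For every real $\theta$, the quantity $\langle\cos2\pi h\theta\rangle_w$ is non-negative, and is non-decreasing in each $s_i$.
\end{lemma}

\begin{proof}
The first claim holds because $w$ is a product of positive definite functions on $\Z$. The derivative in $s_i$ is the covariance of $\cos2\pi h\theta$ and $\cos2\pi h\beta_i$. This is a positive multiple of
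\[
\sum_{h,h'}(\cos2\pi h\theta-\cos2\pi h'\theta)(\cos2\pi h\beta_i-\cos2\pi h'\beta_i)\,w(h)w(h').
\]
Put $k=h+h'$ and $k'=h-h'$. The summand becomes a positive constant times
\[
f(k)f(k')\exp\Big(2\sum_ls_l\cos(\pi k\beta_l)\cos(\pi k'\beta_l)\Big),\qquad f(k)=e^{-k^2/2H^2}\sin(\pi k\theta)\sin(\pi k\beta_i).
\]
On expanding the exponential we get a non-negative combination of terms $F(k)F(k')$ with $F$ real. The sum of such a term over $k\equiv k'\pmod2$ is a sum of two squares.
\end{proof}

The following lemma bounds the cost of forcing a whole block of digits to vanish.

\begin{lemma}\label{pin}
There is $C_0=C_0(b)>0$ such that, for every weight $w$, real $\theta$ and integer $\ell\ge1$,
\[
\log\big\langle e^{-b^{2\ell}\omega(h\theta)}\big\rangle_w\ge-2-C_0\sum_{m=0}^{\ell-1}\langle\omega(hb^m\theta)\rangle_w .
\]
\end{lemma}

\begin{proof}
Implied constants depend only on $b$. Write $x=h\theta$ and $p_m=\langle e^{-b^{2m}\omega(x)}\rangle_w$ for $m\ge-1$. Then $p_0\ge e^{-2}$. Fix $m\ge0$.

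We first show that $p_{m-1}\ll p_{m+1}$. The function $f(x)=(1-b^{m+1}\|x\|)_+$ has non-negative Fourier coefficients. So Lemma~\ref{ginibre} gives $\langle f(x-a)\rangle_w\le\langle f(x)\rangle_w\ll p_{m+1}$ for all real $a$. Moreover $e^{-b^{2m-2}\omega(x)}\le e^{-8b^{2m-2}\|x\|^2}$, and the right side is bounded by a non-negative combination of translates of $f$ whose coefficients have sum $O(1)$. The claim follows.

Now let $u=b^{2m}\omega(x)$, and let $i\in\{0,\dots,m\}$ be least with $b^{m-i}\|x\|\le1/2$. Then $\|b^{m-i}x\|=b^{m-i}\|x\|$, so $u\ll b^{2i}\omega(b^{m-i}x)$. If $i\ge1$, minimality gives $u\ge2b^{2i-2}$. In all cases $b^{2i}e^{-u/2}\ll2^{-i}$. Therefore
\[
e^{-u}-e^{-b^2u}\le b^2ue^{-u}\ll e^{-u/b^2}\sum_{i=0}^m2^{-i}\omega(b^{m-i}x).
\]
By Lemma~\ref{ginibre}, multiplying $w$ by $e^{-u/b^2}$ does not increase the average of $\omega(b^{m-i}x)$. Averaging the last inequality, we get
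\[
\log\frac{p_m}{p_{m+1}}\le\frac{p_m-p_{m+1}}{p_{m+1}}\ll\frac{p_{m-1}}{p_{m+1}}\sum_{i=0}^m2^{-i}\langle\omega(b^{m-i}x)\rangle_w\ll\sum_{i=0}^m2^{-i}\langle\omega(b^{m-i}x)\rangle_w .
\]
Sum this over $0\le m<\ell$.
\end{proof}

\begin{proof}[\rm\textbf{Proof of Proposition~\ref{sum}}]
After rescaling $s$, we may replace $\|\cdot\|^2$ by $\omega$. Put $\lambda=s/(s+C_0)$. Choose $0<c\le\lambda/10$ with $b^{2c}<2$, and let $H=b^{cM}$.

Fix $R\ge1$. Take $R$ disjoint intervals $I_1,\dots,I_R\subseteq\cN$, each of $\ell=\lfloor\#\cN/R\rfloor$ integers, and let $j_a=\max I_a$. Put
\[
f_a(h)=\exp\Big(-s\sum_{j\in I_a}\omega(h\theta_j)\Big),\qquad g_a(h)=\exp\big(-b^{2\ell}\omega(h\theta_{j_a})\big),\qquad w_0(h)=e^{-h^2/H^2}.
\]
The sum to be estimated is at least $1$ and at most $e\,\Theta(w_0f_1\cdots f_R)$.

Let $w$ be any weight, and put $L=\sum_{j\in I_a}\langle\omega(h\theta_j)\rangle_{wf_a}$. Jensen's inequality and Lemma~\ref{pin} give, respectively,
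\[
\log\Theta(w)\ge\log\Theta(wf_a)+sL,\qquad
\log\Theta(wg_a)\ge\log\Theta(wf_ag_a)\ge\log\Theta(wf_a)-C_0L-2 .
\]
Since $(1-\lambda)s=\lambda C_0$, it follows that
\[
\log\Theta(wf_a)\le(1-\lambda)\log\Theta(w)+\lambda\log\Theta(wg_a)+2 .
\]
Apply this for $a=1,\dots,R$ in turn. If $S\subseteq\{1,\dots,R\}$ contains each index independently with probability $\lambda$, we obtain
\begin{equation}\label{erase}
\log\Theta(w_0f_1\cdots f_R)\le2R+\E\log\Theta\Big(w_0\prod_{a\in S}g_a\Big).
\end{equation}

Suppose that $\#S\ge\lambda R/2$. Then $\#S\cdot\ell/2\ge\lambda M/4-O(R)$, while $H^2\le b^{\lambda M/5}$ and $H^2<2^M$. So for large $n$, Lemma~\ref{blocks} applies with $r=\#S$ and $u=\ell/2$. It gives $\prod_{a\in S}g_a(h)\le\exp(-8b^\ell)$ for $1\le|h|\le H^2$. The terms with $|h|>H^2$ are negligible because of $w_0$. Hence $\Theta(w_0\prod_{a\in S}g_a)=1+o(1)$.

By Chebyshev's inequality, $\#S<\lambda R/2$ has probability at most $4/(\lambda R)$. The right side of \eqref{erase} is thus at most $2R+4\log(3H)/(\lambda R)+o(1)$. As $R$ is arbitrary, the proposition follows.
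\end{proof}

\subsection{Proof of Proposition~\ref{cover}}\label{seccover}

We begin with a criterion for a sum of segments to meet every translate of a lattice. All that matters about the constant $2.8$ is that it lies between $e$ and $3$.

\begin{lemma}\label{zono}
Let $\cE_0,\dots,\cE_J\subseteq\Z^d$ be finite sets, with $\cE_0$ spanning $\R^d$, and let $\rho_0,\dots,\rho_J>0$. For a homomorphism $\pi:\Z^d\to\Z^k$, let $\Delta(\pi)$ be the maximum of $|\det(\pi a_1,\dots,\pi a_k)|$ over $a_1,\dots,a_k\in\cE_0$. Suppose that
\begin{equation}\label{crit}
\rho_0k\,\Delta(\pi)^{1/k}+\sum_{i=1}^J\rho_i\rank\pi(\cE_i)\ge2.8\,k
\end{equation}
for all $1\le k\le d$ and all surjective $\pi$. Then every translate of
$\cZ:=\sum_{i=0}^J\sum_{a\in\cE_i}[0,\rho_ia]$ meets $\Z^d$.
\end{lemma}

\begin{proof}
Let $N$ be a large integer. Throughout this proof, $o(1)$ refers to $N\to\infty$ and depends only on the data of the lemma. Write $\C[f]_{<m}$ for the span of $1,f,\dots,f^{m-1}$. A product of vector spaces of functions means the span of the products of their elements. Put
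\[
h_i=\Big\lfloor\frac{\rho_iN}{d+1}\Big\rfloor,\qquad N'=\lfloor\sqrt N\rfloor,\qquad
V_i=\prod_{a\in\cE_i}\C[z^a]_{<(d+1)h_i}\cdot\prod_{l=1}^d\C[z_l]_{<N'}\quad(0\le i\le J).
\]

\medskip\noindent\textbf{Step 1: a minimising valuation.}
For a valuation $v$ and a finite dimensional space $V$ of Laurent polynomials, define
\[
\Sigma_v(V)=\int_0^\infty\dim\big(V/\{f\in V:v(f)>Ns\}\big)\,e^{-s}\,ds .
\]
For every basis of $V$ we have $\Sigma_v(V)\le\sum_fe^{-v(f)/N}$, with equality if the basis is compatible with the filtration by $v$. Also, for a fixed space $U$ and a fixed function $f$,
\begin{equation}\label{concave}
\Sigma_v(U\cdot\C[f]_{<m})/m\quad\text{is non-increasing in }m.
\end{equation}
Indeed, let $U_m$ be the image of $U\cdot\C[f]_{<m}$ modulo the ideal $\{v>Ns\}$, with $U_0=0$. Multiplication by $f$ maps $U_m/U_{m-1}$ onto $U_{m+1}/U_m$, so $\dim U_m$ is concave in $m$.

We claim that
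\[
\Phi(v):=A(v)+\sum_{i=0}^J\log\Sigma_v(V_i)
\]
attains its infimum. For a tuple $\mathcal B=(\mathcal B_i)$ of bases of the spaces $V_i$, let
\[
\Phi_{\mathcal B}(v)=A(v)+\sum_i\log\sum_{f\in\mathcal B_i}e^{-v(f)/N},
\]
so that $\Phi=\min_{\mathcal B}\Phi_{\mathcal B}$. Since $1\in V_i$, we have $\Phi_{\mathcal B}\ge A$. Take a log resolution of the functions in $\mathcal B$. By (V1), it is enough to minimise $\Phi_{\mathcal B}$ over the finitely many closed cones of valuations that are monomial in its normal crossing divisor. On each cone $\Phi_{\mathcal B}$ is continuous and proper, so the minimum exists.

This minimum depends only on the following data: which sets of components meet, and the orders of the functions and of the Jacobian along the components. Resolve the universal family over the variety of all $\mathcal B$. By generic smoothness, the fibres over a non-empty open subset are log resolutions giving the same minimum. Repeat this on the complement. By Noetherian induction, $\min\Phi_{\mathcal B}$ takes finitely many values. This proves the claim.

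Fix a minimiser $v$ found in this way. Thus there is a log resolution $\phi:Y\to\G$ and a closed stratum $S\subseteq Y$, locally defined by components $y_1=\dots=y_m=0$, such that $v$ is monomial in the $y_l$ with positive weights $w=(w_l)$. We allow $m=0$ and $S=Y$. The centre of $v$ is $W=\phi(S)$.

\medskip\noindent\textbf{Step 2: for large $N$, the centre is a point.}
Suppose that $k=\dim W\ge1$. Some $k$ of the $z_l$ form a transcendence basis of $\C(W)$. Extend their lexicographic monomial valuation to $\C(W)$. Its values on the monomials $z^a$ form a group isomorphic to $\Z^k$. This gives a surjection $\pi:\Z^d\to\Z^k$ such that
\begin{equation}\label{indep}
\text{monomials $z^a$ with distinct values of $\pi a$ are linearly independent on $W$.}
\end{equation}

Put $r_i=\rank\pi(\cE_i)$, so $r_0=k$. For each $i$, select $r_i$ elements of $\cE_i$ with linearly independent images under $\pi$. For $i=0$, select them so that they attain $\Delta(\pi)$. By \eqref{indep}, the $r_i$ selected monomials are algebraically independent on $W$.

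Fix an integer $\Delta_0\ge1$ with $\rho_0\Delta_0^{1/d}\ge2.8$. The quotient of $\Z^k$ by the images of the selected elements of $\cE_0$ has order $\Delta(\pi)$. It is generated as a monoid by the images of the unit vectors of $\Z^d$. So there is a set $R_0\subseteq\{0,\dots,\Delta_0\}^d$ of $\min(\Delta(\pi),\Delta_0)$ vectors with distinct images in this quotient. Put $R_i=\{0\}$ for $i\ge1$. By \eqref{crit} and the choice of $\Delta_0$,
\begin{equation}\label{crit2}
\sum_{i:\,r_i\ge1}\rho_ir_i(\#R_i)^{1/r_i}\ge2.8\,k .
\end{equation}

Let $P$ be a general point of $S$, and $\zeta=\phi(P)$. Then $P$ lies on no further component of the divisor, $W$ is smooth at $\zeta$, and $S\to W$ is a submersion at $P$. For each $i$ we choose local coordinates
\[
(y_1,\dots,y_m;\ u_1,\dots,u_k;\ u'_1,\dots,u'_{d-m-k})
\]
at $P$. Here $u_1,\dots,u_k$ are pulled back from functions on $\G$ that are local coordinates on $W$ at $\zeta$. The first $r_i$ of them are the functions $z^a-\zeta^a$ for the selected $a\in\cE_i$.

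Order the monomials $y^pu^qu'^{q'}$ first by $w\cdot p$, then by $|q|=q_1+\dots+q_k$, and then lexicographically. Let $\ini(f)=(p,q,q')$ be the least exponent occurring in $\phi^*f$. Then $\ini(fg)=\ini(f)+\ini(g)$ and $w\cdot p=v(f)$. The number $|q|$ is the least order of vanishing, along the fibre of $S\to W$ through $P$, of the coefficients of those $y^p$ that have weight $v(f)$. It is therefore the same for all our coordinate systems. The set $\ini(V)$ of initial exponents of non-zero elements of $V$ has $\dim V$ elements, and
\[
\Sigma_v(V)=\sum_{(p,q,q')\in\ini(V)}e^{-w\cdot p/N}.
\]
Let $\E_i$ be the average over $\ini(V_i)$ with these weights. Let $\mathcal B_i$ be a basis of $V_i$ with distinct initial exponents.

In one of the coordinate systems, let $v_\sigma$ be the monomial valuation with weights $w$ on $y$, $\sigma$ on each $u_l$, and $0$ on $u'$. Then $A(v_\sigma)=A(v)+k\sigma$. For small $\sigma>0$ and each basis element $f$, we have $v_\sigma(f)=v(f)+\sigma|q|$. Since $\Phi_{\mathcal B}(v_\sigma)\ge\Phi(v)=\Phi_{\mathcal B}(v)$, differentiation at $\sigma=0$ gives
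\begin{equation}\label{upperq}
\sum_i\E_i|q|\le kN .
\end{equation}
We shall show that, whenever $r_i\ge1$,
\begin{equation}\label{lowerq}
\E_i|q|\ge(e^{-1}-o(1))\,\rho_ir_i(\#R_i)^{1/r_i}N .
\end{equation}
For large $N$ this contradicts \eqref{crit2} and \eqref{upperq}, because $2.8>e$.

Fix $i$. Write $r,h,R$ for $r_i,h_i,R_i$, and let $f_1,\dots,f_r$ be the selected monomials. Let $V^*$ be the span of the monomials $z^af_1^{l_1}\cdots f_r^{l_r}$ with $a\in R$ and $0\le l_1,\dots,l_r<h$. By \eqref{indep}, this space has dimension $L_0^r$, where $L_0:=(\#R)^{1/r}h$, and it restricts injectively to $W$. The restriction of any of its elements to $S$ is a power series in $u_1,\dots,u_r$ alone. For $i=0$ this is because $r=k$, and for $i\ge1$ it is because $R=\{0\}$. So $\ini(V^*)$ lies in the copy of $\Z^r$ given by the exponents $q_1,\dots,q_r$.

Define $V'$ as we defined $V_i$, but with $dh$ in place of $(d+1)h$ in the $r$ selected factors, and with $N'-\Delta_0$ in place of $N'$. Then $V'\cdot V^*\cdot\prod_{l\le r}\C[f_l]_{<2}\subseteq V_i$. Together with \eqref{concave}, this gives
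\begin{equation}\label{incl}
\ini(V')+\ini(V^*)+\{0,1\}^r\subseteq\ini(V_i),\qquad
\frac{\Sigma_v(V')}{\Sigma_v(V_i)}\ge\Big(1-\frac1{d+1}\Big)^r-o(1).
\end{equation}

Cut the exponents into cosets of $\Z^r$. The weight $e^{-w\cdot p/N}$ is constant on each coset. Suppose that a coset contains $L^r$ points of $\ini(V_i)$ and $L_1^r>0$ points of $\ini(V')$. Replace each point by a unit cube and apply the Brunn--Minkowski inequality to the inclusion in \eqref{incl}. This gives $L\ge L_1+L_0$. Regard $L$ as a function on $\ini(V_i)$, and put $\Psi(s)=(1-1/s)_+^r$, with $\Psi(0)=0$. We obtain
\[
\E_i\Psi(L/L_0)\ge\Sigma_v(V')/\Sigma_v(V_i)\ge\Psi(d+1)-o(1).
\]
The function $\Psi$ is convex on $[0,(r+1)/2]$ and concave afterwards. Its tangent at $d+1\ge r+1$ has positive slope and is non-negative at $0$. So the tangent lies above the whole graph, and it follows that $\E_iL\ge(d+1-o(1))L_0$.

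Among subsets of $\R_{\ge0}^r$ of volume $L^r$, the mean of the coordinate sum is least for a simplex $\{q_1+\dots+q_r\le\text{const}\}$. There it equals $\frac r{r+1}(r!)^{1/r}L\ge rL/e$. Passing to unit cubes again, we get $\E_i|q|\ge(r/e)\E_iL-r/2$. This proves \eqref{lowerq}.

From now on $N$ is large and the centre of $v$ is a point $\zeta$.

\medskip\noindent\textbf{Step 3: a threshold singularity at $\zeta$.}
Take bases with $\Phi_{\mathcal B}(v)=\Phi(v)$. For $f\in\mathcal B_i$, put
\[
c_f=\frac{e^{-v(f)/N}}{N\,\Sigma_v(V_i)}.
\]
Sums and products over $f$ are taken over the disjoint union of the $\mathcal B_i$. Differentiating $\Phi_{\mathcal B}(sv)$ at its minimum $s=1$ gives
\begin{equation}\label{place}
A(v)=\sum_fc_fv(f).
\end{equation}
We claim that every non-trivial valuation $v'$ whose centre contains $\zeta$ satisfies
\begin{equation}\label{lc}
A(v')\ge\sum_fc_fv'(f).
\end{equation}
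To prove this we combine two valuations by means of the summation formula, as in \cite{XZ}. Let $\sigma>0$, $A_0=A(v)+\sigma A(v')$ and $s_f=v(f)+\sigma v'(f)$. Let $Q$ be a large integer, and put $m_f=\lceil QA_0/s_f\rceil$ for those $f$ with $s_f>0$.

If numbers $c'_f\ge0$, indexed by these $f$, have sum $1/Q$, then $\sum c'_fm_fs_f\ge A_0$. So one of $v$ and $v'$ shows, by (V2), that $\prod(f^{m_f})^{c'_f}$ is singular at $\zeta$. By (V3) and (V2), there is a non-trivial valuation $v''$ with $A(v'')\le m_fv''(f)/Q$ for all these $f$. Scale it so that $A(v'')=A_0$. Then $v''(f)\ge QA_0/m_f$, which tends to $s_f$ as $Q\to\infty$. From $\Phi_{\mathcal B}(v'')\ge\Phi(v)$ we deduce that
\[
\Phi(v)\le A(v)+\sigma A(v')+\sum_i\log\sum_{f\in\mathcal B_i}e^{-(v(f)+\sigma v'(f))/N}.
\]
Equality holds at $\sigma=0$, and differentiation there gives \eqref{lc}.

\medskip\noindent\textbf{Step 4: producing a lattice point.}
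Fix $\xi\in\R^d$ and $0<\eta<1$. Put $\kappa=A(v)/v(\mathfrak m_\zeta)$, where $\mathfrak m_\zeta$ is the maximal ideal of $\zeta$. Write $\mathbf r=(\log|z_1|,\dots,\log|z_d|)$ and
\[
\varphi=2(1-\eta)\sum_fc_f\log|f|+\eta\kappa\log|z-\zeta|^2+\eta\sum_l\log(1+|z_l|^2)-2\,\xi\cdot\mathbf r .
\]
By \eqref{lc} and (V2), $e^{-\varphi}$ is locally integrable on a punctured neighbourhood of $\zeta$. By \eqref{place} and (V2), it is not integrable near $\zeta$. Apply (V4) to a cut-off function $\chi$ that has small support and equals $1$ near $\zeta$. The resulting $\chi_1$ is holomorphic near $\zeta$ and must vanish at $\zeta$. So $F=\chi-\chi_1$ is a non-zero holomorphic function on $\G$.

The $c_f$ with $f\in\mathcal B_i$ have sum $1/N$. By the definition of the $V_i$, it follows that $\varphi\le2H(\mathbf r)-2\,\xi\cdot\mathbf r+O(1)$, where $H$ is the support function of
\[
\cZ'=(1-\eta)\cZ+\big((J+1)N^{-1/2}+\eta(\kappa+1)\big)[0,1]^d .
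\]
Hence $|F|^2e^{2\xi\cdot\mathbf r-2H(\mathbf r)}$ is integrable. Let $z^a$ occur in the Laurent series of $F$. Parseval's identity on the tori $\mathbf r=\text{const}$ gives
\[
\int_{\R^d}e^{2(a+\xi)\cdot\mathbf r-2H(\mathbf r)}\,d\mathbf r<\infty .
\]
This forces $a+\xi\in\cZ'$, since otherwise the integrand exceeds $1$ on an open cone. Let $\eta\to0$ and then $N\to\infty$. As $\cZ$ is compact, it meets $\Z^d+\xi$.
\end{proof}

\begin{proof}[\rm\textbf{Proof of Proposition~\ref{cover}}]
Let $d=1+J(m+1)$, and denote the unit vectors of $\R^d$ by $\mathbf e_0$ and $\mathbf e_{ij}$. Consider the lattice
\[
\Lambda=\Big\{K\Big(\sum_{i,j}\epsilon_{ij}\vartheta_{ij}-p\Big)\mathbf e_0+\sum_{i,j}\epsilon_{ij}\mathbf e_{ij}\ :\ p,\epsilon_{ij}\in\Z\Big\}.
\]
It suffices to find a point of $\Lambda$ in the open cube $(Ky-\frac32,Ky+\frac32)\times(-1,2)^{d-1}$, which has side $3$. The dual lattice $\Lambda^*$ consists of the vectors $\xi$ such that, for some $h\in\Z$,
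\begin{equation}\label{dual}
\xi_0=h/K,\qquad \xi_{ij}\equiv-h\vartheta_{ij}\pmod1 .
\end{equation}

Choose an integer $Q\ge1$ with $Q\Z^d\subseteq\Lambda$. We apply Lemma~\ref{zono}, with $\Lambda$ in place of $\Z^d$, to
\begin{gather*}
\cE_0=\{Q\mathbf e_0\}\cup\{Q\mathbf e_{ij}\}_{i,j},\qquad\rho_0=2.8/Q,\\
\cE_i=\{b_{ij}\mathbf e_{ij}-\mathbf e_{i,j+1}:0\le j<m\},\qquad\rho_i=\frac1{10(B+1)}\quad(1\le i\le J).
\end{gather*}
The set $\cZ$ lies in a cube of side $2.9$, so it only remains to verify \eqref{crit}.

A surjection $\pi:\Lambda\to\Z^k$ is given by a basis of a subgroup $\Gamma\subseteq\Lambda^*$ of rank $k$. Choose $i\ge1$ for which $r=\rank\pi(\cE_i)$ is least. Let $\Gamma_1$ be the subgroup of $\Gamma$ orthogonal to $\cE_i$. Let $\Gamma_2$ be the kernel of $\xi\mapsto(\xi_0,\xi_{im})$ on $\Gamma_1$. We choose linear forms on each of the lattices $\Gamma/\Gamma_1$, $\Gamma_1/\Gamma_2$ and $\Gamma_2$.
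\begin{itemize}
\item On $\Gamma/\Gamma_1$, take $r$ independent forms $b_{ij}\xi_{ij}-\xi_{i,j+1}$. They are integer valued, so their determinant is at least $1$ in modulus.
\item On $\Gamma_1$ we have $\xi_{im}=b_{i0}\cdots b_{i,m-1}\xi_{i0}$. By \eqref{hyp} and \eqref{dual}, the image of $\Gamma_1$ in $\R^2$ has no non-zero point in $(-1,1)^2$. If the image has rank one, one of the forms $\xi_0,\xi_{im}$ is at least $1$ in modulus on its generator. If it has rank two, these two forms have determinant at least $1$ in modulus, by Minkowski's theorem.
\item On $\Gamma_2$ we have $h=0$, so all coordinates are integers. Any maximal independent set of coordinates has determinant at least $1$ in modulus.
\end{itemize}
Together these are $k$ forms whose matrix, in a suitable basis of $\Gamma$, is block triangular. So its determinant is at least $1$ in modulus. Expand the first $r$ forms by multilinearity. We find $k$ coordinates whose determinant on $\Gamma$ is at least $(B+1)^{-r}$ in modulus. The left side of \eqref{crit} is therefore at least
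\[
2.8\,k(B+1)^{-r/k}+\frac{Jr}{10(B+1)}\ge2.8\,k+r\Big(\frac J{10(B+1)}-2.8\log(B+1)\Big)\ge2.8\,k .\qedhere
\]
\end{proof}

\subsection{The last step: proving the theorem}\label{last}

\begin{proof}[\rm\textbf{Proof of Theorem~\ref{local}}]
The positive constants $c_1,c_2,C_1,C_2$ below depend only on $b$. Let
\[
X=\sum_{j\in\cN}x_j\theta_j,\qquad K=\lceil b^{c_2M}\rceil ,
\]
where the $x_j$ are independent and uniform on $D$, and $c_2$ will be chosen small. Fix a smooth function $\chi:\R\to[0,1]$ that is supported in $(-3,3)$ and equals $1$ on $[-2,2]$. Put
\[
G(x)=K\sum_{p\in\Z}\chi(K(x+p))=\sum_{h\in\Z}\widehat\chi(h/K)\,e^{2\pi ihx}.
\]
We shall prove that
\begin{equation}\label{goal}
\E\,G(X-y)=e^{o(n)}\qquad\text{uniformly in }y\in\R .
\end{equation}
It follows that $X$ lies in a given arc of length $4/K$ with probability at most $e^{o(n)}/K$, and in a given arc of length $6/K$ with probability at least $e^{-o(n)}/K$. By covering and packing, $\Prob(X\in U)=|U|e^{o(n)}$ whenever $|U|\ge6/K$. Once the digits outside $\cN$ are fixed, $t^nx$ is a translate of $X$. Since $M\le\gamma\nu/2$, this gives the theorem with $c(b)=c_2\log2/(4\log b)$.

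\medskip\noindent\textbf{A polynomial.}
Given $I\subseteq\cN$ and digits $x_j^*\in D$ for $j\in I$, replace the law of each $x_j$ with $j\in I$ by
\[
(1-z)\cdot(\text{point mass at }x_j^*)+z\cdot(\text{uniform measure on }D).
\]
Let $F(z)$ be the integral of $G(X-y)$ for the resulting product measure. This is a polynomial in $z\in\C$. It is non-negative on $[0,1]$, and $F(1)=\E\,G(X-y)$.

Let $g$ be the greatest common divisor of the differences of elements of $D$, and let $\widehat D(\xi)=\E\,e^{2\pi ix_1\xi}$. We have $1-|\widehat D(\xi)|^2=\E\,\omega((x_1-x_2)\xi)$, and $g$ is an integer combination of the differences. Hence
\[
|\widehat D(\xi)|\le e^{-2c_1\|g\xi\|^2}.
\]
Since $g$ divides all the differences, we also have
\[
|(1-z)e^{2\pi ix^*_j\xi}+z\widehat D(\xi)|\le1+C_1\|g\xi\|\qquad(|z|\le2).
\]
Expand $G$ in its Fourier series, and write $\delta_j=\delta_j(h)=\|gh\theta_j\|$. The terms with $|h|>K^2$ contribute $O(1)$, because $\widehat\chi$ decays rapidly and $(1+C_1)^{\#\cN}\le K^{O(1)}$. Therefore
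\begin{equation}\label{disc}
\max_{|z|\le2}|F(z)|\ll\sum_{|h|\le K^2}\exp\Big(-2c_1\sum_{j\in\cN}\delta_j^2\Big)\prod_{j\in I}(1+C_2\delta_j).
\end{equation}
The right side depends on $I$, but not on $y$ or on the digits $x_j^*$.

\medskip\noindent\textbf{The choice of $I$.}
Let $\ell=\lceil4b^2C_2/c_1\rceil$, $B=b^{2\ell}$, $J=\lceil28(B+1)\log(B+1)\rceil$ and $m=\lceil2\ell^{-1}\log_bK\rceil+1$. Choose $c_2\le1$ so small that, for large $n$,
\[
J(m+1)\ell\le\#\cN,\qquad bK<2^M,\qquad gK^2\le b^{c(b,c_1)M},
\]
where $c(b,c_1)$ is given by Proposition~\ref{sum}. Take $J$ disjoint intervals in $\cN$, each made of $m+1$ consecutive blocks of $\ell$ integers. Form $I$ by choosing one element from each block, uniformly and independently.

If $\delta_j<1/(2b)$ then $\delta_{j-1}=b\delta_j$. So each maximal run of such terms has sum at most $1/b$. At most $4b^2\sum\delta_j^2$ terms lie outside these runs. It follows that $\sum_{j\in\cN}\delta_j\le4b^2\sum_{j\in\cN}\delta_j^2+1$, and so
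\[
\E_I\prod_{j\in I}(1+C_2\delta_j)\le\exp\Big(\frac{C_2}\ell\sum_{j\in\cN}\delta_j\Big)\ll\exp\Big(c_1\sum_{j\in\cN}\delta_j^2\Big).
\]
By Proposition~\ref{sum}, the right side of \eqref{disc} has mean at most $e^{o(n)}$. We may thus fix $I$ so that, for all $y$ and all digits $x_j^*$,
\begin{equation}\label{small}
\max_{|z|\le2}|F(z)|\le e^{o(n)}.
\end{equation}
Taking $z=1$ gives the upper bound in \eqref{goal}.

\medskip\noindent\textbf{The choice of the digits.}
Take two digits $a<a'$ in $D$. Let $j_{i0}>\dots>j_{im}$ be the elements of $I$ in the $i$-th interval, and put $\vartheta_{il}=(a'-a)\theta_{j_{il}}$. The ratios $\vartheta_{i,l+1}/\vartheta_{il}$ are positive integers not exceeding $B$. Their product is at least $b^{(m-1)\ell}\ge K^2$. Lemma~\ref{blocks}, with $r=1$ and $b^u=K^2$, gives $\|h\vartheta_{i0}\|\ge K^{-2}$ for $1\le h<K$ and large $n$. So Proposition~\ref{cover} applies.

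By the pigeonhole principle, there is $y'$ such that $\sum_{j\in\cN\setminus I}x_j\theta_j$ lies within $1/(2K)$ of $y'$ modulo one with probability at least $1/K$. By Proposition~\ref{cover}, we can choose $x_j^*\in\{a,a'\}$ with
\[
\Big\|\sum_{j\in I}x_j^*\theta_j+y'-y\Big\|<\frac3{2K}.
\]
Since $G(x)\ge K$ when $\|x\|\le2/K$, this choice gives $F(0)\ge1$.

\medskip\noindent\textbf{The maximum principle.}
Fix $0<\eta<1$. Slit the disc $|z|<2$ along the segment $[1-\eta,1]$. Let $\beta>0$ be the harmonic measure of the segment as seen from $0$. It depends only on $\eta$. Since $\log|F|$ is subharmonic,
\[
0\le\log F(0)\le\beta\log\max_{[1-\eta,1]}F+(1-\beta)\log\max_{|z|=2}|F| .
\]
By \eqref{small}, there is $z\in[1-\eta,1]$ with $F(z)\ge e^{-o(n)}$. For this $z$, the law of each digit with index in $I$ is at most $1+\eta b$ times the uniform law. As $G\ge0$, we conclude that
\[
\E\,G(X-y)=F(1)\ge(1+\eta b)^{-\#I}F(z)\ge e^{-\eta b\nu-o(n)},
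\]
uniformly in $y$. Since $\eta$ is arbitrary, this is the lower bound in \eqref{goal}.
\end{proof}

\end{document}
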